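\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sF}{\mathsf{F}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[$C^2$ estimates for admissible solutions]
{Second order estimates for admissible solutions of complex Hessian equations with gradient terms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an \emph{a priori} bound for the full real Hessian of solutions in the cone $\Gamma_k$ of the complex $k$-Hessian equation on a compact Hermitian manifold, for every $1\le k\le n$. The right hand side is an arbitrary smooth positive function of the point, the solution and its gradient, and the left hand side may contain arbitrary linear gradient terms. The estimate extends to a class of concave operators which includes logarithmically concave sums of Hessian operators.
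\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\omega)$ be a closed Hermitian manifold of complex dimension $n\ge 2$. To a function $u\in C^\infty(M)$ we associate the real $(1,1)$-form
\begin{equation}\label{g}
g=\chi(x,u)+A(x,u)[du]+\sqrt{-1}\,\partial\bar\partial u .
\end{equation}
Here $\chi(x,t)$ is a real $(1,1)$-form, $A(x,t)$ is a linear map from $T_x^*M$ to real $(1,1)$-forms, and both are smooth in $(x,t)\in M\times\mathbb R$. The usual example is $A[du]=\sqrt{-1}\,a\wedge\bar\partial u-\sqrt{-1}\,\bar a\wedge\partial u$ for a $(1,0)$-form $a$. Writing $\lambda(g)$ for the eigenvalues of $g$ relative to $\omega$, we study the equation
\begin{equation}\label{eqn}
Q(\lambda(g)):=\sum_{s=1}^k\alpha_s\sigma_s(\lambda(g))=\psi(x,u,du),\qquad 1\le k\le n,
\end{equation}
where $\sigma_s$ is the $s$-th elementary symmetric function, the $\alpha_s\ge0$ are constants with $\alpha_k>0$, and $\psi$ is smooth and positive. A solution is \emph{admissible} if $\lambda(g)$ lies everywhere in
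\[
\Gamma_k=\{\lambda\in\mathbb R^n:\ \sigma_1(\lambda)>0,\dots,\sigma_k(\lambda)>0\}.
\]
For the $k$-Hessian equation, $Q=\sigma_k$, this is the natural ellipticity condition \cite{CNS}.

Gradient terms occur in several equations of complex geometry, for instance in the Fu--Yau equation \cite{FY} and in the equation behind the Gauduchon conjecture \cite{STW}. For $Q=\sigma_k$ and general $\psi$, Phong--Picard--Zhang \cite{PPZ} bounded $\partial\bar\partial u$ on K\"ahler manifolds when $\lambda(g)\in\Gamma_n$. Dong--Li \cite{DL} extended this to Hermitian manifolds, with gradient terms on both sides. Dong \cite{D} obtained the bound for \eqref{eqn} when $\lambda(g)\in\Gamma_{k+1}$, $\chi\ge\varepsilon\omega$, and $Q$ is quotient concave in the sense of Li--Ren--Wang \cite{LRW}.

The extra convexity has since been weakened. Chen--Tu--Xiang \cite{CTX} treated semi-convex solutions of the $k$-Hessian equation. Dong--Zhang \cite{DZ} treated sums of Hessian operators satisfying a real root hypothesis, under the assumption $\lambda_{\min}>-\delta\lambda_{\max}$ with $\delta$ sufficiently small. For $k=2$, Chu--Huang--Zhu \cite{CHZ} showed that admissibility suffices. Whether it suffices in general is left open in \cite{D}, and is stated in \cite{DZ} as an open problem for $Q=\sigma_k$ and $2<k<n$. We show that it does.

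Let $\nabla$ be the Levi-Civita connection of the underlying Riemannian metric.

\begin{theorem}\label{thm1}
Suppose that $\log Q$ is concave on $\Gamma_k$, as is the case for $Q=\sigma_k$. Let $u\in C^\infty(M)$ be an admissible solution of \eqref{eqn} with $|u|\le K$ and $|\nabla u|\le K$. Assume that $\lambda(\chi(x,u(x)))$ lies in a compact set $\mathcal K\subset\Gamma_k$ for all $x\in M$. Then
\[
\sup_M|\nabla^2u|\le C,
\]
where $C$ depends only on $(M,\omega)$, $Q$, $\chi$, $A$, $\psi$, $\mathcal K$ and $K$.
\end{theorem}

The proof uses only two properties of the operator. Let $\Gamma\subset\mathbb R^n$ be an open convex symmetric set. Let $f\in C^\infty(\Gamma)$ be a symmetric function such that, for some $c_0>0$,
\begin{equation}\label{structure}
f\ \text{is concave},\qquad
f_i(\lambda):=\frac{\partial f}{\partial\lambda_i}(\lambda)\ge\frac{c_0}{1+|\lambda|}\quad\text{on }\Gamma,\quad 1\le i\le n.
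\end{equation}

\begin{theorem}\label{thm2}
Assume \eqref{structure} and let $\Psi(x,t,p)$ be smooth. Let $u\in C^\infty(M)$ satisfy $|u|\le K$, $|\nabla u|\le K$ and
\begin{equation}\label{general}
f(\lambda(g))=\Psi(x,u,du),\qquad \lambda(g)\in\Gamma .
\end{equation}
Assume that $\lambda(\chi(x,u(x)))$ lies in a compact set $\mathcal K\subset\Gamma$ for all $x\in M$. Then $\sup_M|\nabla^2u|\le C$, where $C$ depends only on $(M,\omega)$, $f$, $\mathcal K$, $K$ and bounds for the $C^2$ norms of $\chi$, $A$, $\Psi$ on $\{|t|\le K,\ |p|\le 2K\}$.
\end{theorem}

\begin{remark}\label{compare}
The assumption on $\chi$ in Theorem \ref{thm1} holds if $\chi\ge\varepsilon\omega$. For $k\geq2$, quotient concavity includes the concavity of $(Q/(\sigma_1+c))^{1/(k-1)}$ for a constant $c\ge0$. Taking logarithms shows that $\log Q$ is then concave. So Theorem \ref{thm1} contains the main theorem of \cite{D}, with $\Gamma_{k+1}$ replaced by $\Gamma_k$.

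The operators of \cite{DZ} have the form $\sigma_k(\lambda,y)$ with $y\in\mathbb R^m$ fixed, on the set $\Gamma=\{\lambda:(\lambda,y)\in\Gamma_k\subset\mathbb R^{n+m}\}$. Their logarithms satisfy \eqref{structure}, as we check in Section 2. Hence the main theorem of \cite{DZ} holds without the assumption $\lambda_{\min}>-\delta\lambda_{\max}$.
\end{remark}

\begin{remark}
If $\chi$ and $A$ do not depend on $u$, the assumption on $\chi$ can be dropped. Indeed, if there are solutions at all, we can fix one function $\underline u$ whose form \eqref{g} has eigenvalues in $\Gamma$. We take this form as the new $\chi$ and apply the theorem to $u-\underline u$.
\end{remark}

\begin{remark}
Theorem \ref{thm2} also holds on closed almost Hermitian manifolds, and for real Hessian equations on closed Riemannian manifolds. It becomes false if $(1+|\lambda|)^{-1}$ in \eqref{structure} is replaced by $(1+|\lambda|)^{-1-\delta}$, for any $\delta>0$. See Remarks \ref{real} and \ref{sharp}.
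\end{remark}

When there are no gradient terms, the second order estimate for the complex $k$-Hessian equation is due to Hou--Ma--Wu \cite{HMW} in the K\"ahler case, and to Sz\'ekelyhidi \cite{Sz} and Zhang \cite{Zh} in the Hermitian case. A right hand side which is not convex in $du$ produces a negative term quadratic in $\nabla^2u$ when the equation is differentiated twice. The usual remedy is a large multiple of $|\nabla u|^2$ in the test function. This creates negative third order terms, which must be controlled by a refined concavity inequality for $\sigma_k$. For the corresponding real curvature equation, estimates were obtained by Guan--Ren--Wang \cite{GRW} for convex solutions and for $k=2$, and by Ren--Wang \cite{RW1,RW2} for $k=n-1,n-2$. Recently Yan \cite{Yan} reached $k\ge n/2$, and Yang \cite{Yang} independently reached $k>n/2$. In the complex case fewer good third order terms are available.

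Our proof uses no such inequality, and the equation is differentiated only once. We work with the Taylor remainder
\begin{equation}\label{W}
W(x,h)=u(\exp_xh)-u(x)-du_x(h),\qquad h\in T_xM,
\end{equation}
and apply the maximum principle to a sum, over dyadic scales, of its penalized maxima in $h$. The errors caused by $\Psi$ at the different scales form two geometric series. Their sum is $O(1+|\nabla^2u|)$, however many scales there are, and by \eqref{structure} it is absorbed by adding a multiple of $|\nabla u|^2$ to the test function. This gives a uniform modulus of continuity for $du$. We can then replace $|\nabla u|^2$ by $|du-\eta|^2$, where $\eta$ is a smooth approximation of $du$. A large multiple of this function still has small oscillation, and a second maximum principle argument bounds the Hessian.

Several of the tools are classical. Doubling of variables with a quadratic penalty comes from the theory of viscosity solutions, see Ishii--Lions \cite{IL}. Differentiating an invariant equation along rotations goes back to Caffarelli--Nirenberg--Spruck \cite{CNS}, and our choice of rotation is in the spirit of Krylov's quasiderivatives \cite{Kr}. The exponential weight in $u$ is the one used in \cite{D} and in many earlier papers. For curvature estimates which depend on a modulus of continuity of the gradient, see for example Fan--Shankar \cite{FS}.

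Section 2 sets up the notation and proves a differential inequality for $W$. Section 3 contains the two maximum principle arguments.

\section{Preliminaries}

We begin with two standard facts. The function $\log\sigma_s$ is concave on the convex cone $\Gamma_s$ (see \cite{CNS}), and
\begin{equation}\label{sigma}
\lambda_{\max}\,\frac{\partial\sigma_s}{\partial\lambda_i}(\lambda)\ge\frac sn\,\sigma_s(\lambda)\qquad\text{for }\lambda\in\Gamma_s,\ 1\le i\le n
\end{equation}
(see \cite{HMW}, or \cite[Lemma 2.1]{D}). Since $\Gamma_k\subset\Gamma_s$ for $s\le k$, it follows that $\partial_i\log Q\ge 1/(n|\lambda|)$ on $\Gamma_k$. Thus Theorem \ref{thm1} is the case $f=\log Q$, $\Psi=\log\psi$ of Theorem \ref{thm2}. The same two facts in $n+m$ variables give \eqref{structure} for the function $\log\sigma_k(\lambda,y)$ of Remark \ref{compare}.

From now on $u$ is as in Theorem \ref{thm2}. Positive constants $c$, $C$, and the constants implied by $O(\cdot)$, depend only on the data listed there. Dependence on further parameters is shown by subscripts, as in $C_\Lambda$.

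We write the equation in real form. Let $J$ be the complex structure of $M$, so that the Riemannian metric is $\omega(\cdot,J\cdot)$. Let $J_0$ be the standard complex structure of $\mathbb R^{2n}$. We regard $U(n)$ as the group of orthogonal matrices commuting with $J_0$, and denote its Lie algebra by $\mathfrak u(n)$. For a real symmetric $2n\times2n$ matrix $X$, the eigenvalues of $\frac12(X+J_0^TXJ_0)$ occur in equal pairs. Let $\lambda(X)\in\mathbb R^n$ list one from each pair, and put $F(X)=f(\lambda(X))$. By standard properties of functions of eigenvalues \cite{B,CNS}, $F$ is smooth and concave on the open convex set $\{X:\lambda(X)\in\Gamma\}$. Its derivative is a symmetric matrix which commutes with $J_0$ and has eigenvalues $f_i/2$. Clearly
\begin{equation}\label{inv}
F(U^TXU)=F(X)\qquad\text{for }U\in U(n).
\end{equation}

Fix $x_0\in M$ and take geodesic normal coordinates centered at $x_0$, with $J=J_0$ at the origin. The symbol $D$ and subscripts on functions of $x$ denote partial derivatives in these coordinates. We work in a ball of a small uniform radius $r_0\le1$. The Gram--Schmidt process gives complex linear isometries $P(x):\mathbb R^{2n}\to T_xM$, viewed as matrices, with $P(0)=I$ and uniformly bounded derivatives. The tensor $\sqrt{-1}\,\partial\bar\partial u(\cdot,J\cdot)$ differs from the $J$-invariant part of $D^2u$ by a term linear in $Du$. So \eqref{general} becomes
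\begin{equation}\label{local}
F(P^TGP)=\Psi(x,u,Du),\qquad G=D^2u+B(x,u,Du),
\end{equation}
where
\[
B(x,t,p)=B^0(x,t)+\sum_{i=1}^{2n}p_iB^i(x,t)
\]
is a symmetric matrix and $B^0=\chi(\cdot,J\cdot)$.

The following quantities are evaluated at the origin. Let $\sF=(F^{ij})$ be the derivative of $F$ at $G(0)$, and let
\[
Lv=F^{ij}v_{ij}+\beta\cdot Dv,\qquad \beta_i=\tr(\sF B^i)-\Psi_{p_i}.
\]
Then $Lv\le0$ if $v$ has a local maximum at $x_0$. For a vector $\xi$ and a matrix $S$ put $|\xi|_F^2=\xi^T\sF\xi$ and $|S|_F^2=\tr(S\sF S^T)$. Finally, set
\[
Y=D^2u(0)=\nabla^2u(x_0),\qquad \ell=1+|Y|,\qquad \cE=|Y|_F^2,\qquad \cF=1+\tr\sF .
\]
We shall often use $|\beta|\le C\cF$ and the elementary inequalities
\[
|S^T\xi|_F\le|S|_F|\xi|,\qquad |\tr(\sF S^TS')|\le|S|_F|S'|_F,\qquad |S|_F\le\sqrt{\cF}\,|S|.
\]

\begin{lemma}\label{basic}
We have $\Delta u\ge-C$ on $M$, and at $x_0$
\begin{gather}
|\xi|^2\le C\ell\,|\xi|_F^2\quad\text{for all }\xi,\qquad \ell\le C(\cE+1),\label{ell}\\
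-Lu\ge c\cF-C.\label{Lu}
\end{gather}
If $\eta$ is a $1$-form with $\|\eta\|_{C^2}\le H$, then
\begin{equation}\label{Lgrad}
L|du-\eta|^2\ge\cE-C_H\cF .
\end{equation}
\end{lemma}

\begin{proof}
Being convex and symmetric, $\Gamma$ contains a point $e=(t_0,\dots,t_0)$. By concavity,
\[
-C\le f(\lambda(g))\le f(e)+f_1(e)\big(\sigma_1(\lambda(g))-nt_0\big).
\]
Since $f_1(e)>0$ and $\sigma_1(\lambda(g))=\frac12\Delta u+O(1)$, we get $\Delta u\ge-C$.

The first inequality in \eqref{ell} follows from \eqref{structure} and $|\lambda(g)|\le C\ell$. It gives $|Y|^2\le C\ell\cE$, and hence the second.

Choose $\varepsilon>0$ with $\mathcal K-(\varepsilon,\dots,\varepsilon)\subset\Gamma$. Concavity gives
\[
\tr\big(\sF(B^0-\varepsilon I-G)\big)\ge F(B^0-\varepsilon I)-F(G)\ge-C.
\]
As $-Lu=\tr(\sF(B^0-G))+\Psi_p\cdot Du$, this proves \eqref{Lu}.

Differentiating \eqref{local} at the origin, we find
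\[
\tr\big(\sF(\partial_iG+2(\partial_iP)^TG)\big)=\Psi_p\cdot Du_i+O(1),
\]
so that $|Lu_i|\le C(\cF+\sqrt{\cE\cF})$. The first derivatives of the metric vanish at the origin. Therefore, with $(D\eta)_{ij}=\partial_j\eta_i$,
\[
L|du-\eta|^2\ge2|Y-D\eta|_F^2-C_H(\cF+\sqrt{\cE\cF})\ge\cE-C_H\cF.\qedhere
\]
\end{proof}

We turn to the function $W$ in \eqref{W}. It is smooth on $TM$, and
\begin{equation}\label{Wbound}
|W(x,h)|\le2K|h|,\qquad |W(x,h)|\le\tfrac12|h|^2\sup_M|\nabla^2u| .
\end{equation}
In our coordinates $W(x_0,h)=u(h)-u(0)-Du(0)\cdot h$ for $|h|<r_0$. In the next lemma we extend $h$ to a vector field $V$ for which the differential of $x\mapsto\exp_xV(x)$ at $x_0$ is exactly unitary. As a result, no error term involves the Hessian of $u$ at the second point.

\begin{lemma}\label{twopoint}
Let $|h|<r_0$, and let $E\in\mathfrak u(n)$ with $|E|\le1$. Put $q=Du(h)-Du(0)$ and $\rho=|h|+|E|$. There is a matrix $S=E+O(|h|+\rho^2)$ such that, with $V(x)=h+Sx$, the function $w(x)=W(x,V(x))$ satisfies at the origin
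\begin{equation}\label{Dw}
Dw=q-Yh+S^Tq+O(|h|^2)
\end{equation}
and
\begin{equation}\label{Lw}
\begin{aligned}
Lw\ge{}& q\cdot S\beta-C|q|^2-C\cF\big(|w|+|q||h|\big)\\
&-C|q|\sqrt{\cF}\,|E|_F-C\rho^2(\cE+\cF).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Write $\exp_xv=x+v+R(x,v)$. Then $R(x,0)=0$ and $R_v(x,0)=0$, so that $|R_x|+|R_{xx}|\le C|v|^2$ and $|R_{xv}|\le C|v|$. Moreover $R(0,v)=0$, because the coordinates are normal. For $|t|\le1$ put $U(t)=P(th)e^{tE}$, and define
\[
Z=U'(0)=E+\partial_hP(0),\qquad S=U(1)-I-R_x(0,h),
\]
where $\partial_h=h\cdot D$. Then $U(1)=I+Z+O(\rho^2)$ and $S=Z+O(\rho^2)$. The map $\Phi(x)=\exp_xV(x)$ satisfies
\[
\Phi(0)=h,\qquad D\Phi(0)=U(1),\qquad D^2\Phi(0)=O(\rho^2).
\]
Since $w=u\circ\Phi-u-V\cdot Du$, at the origin we have
\begin{align*}
Dw&=U(1)^TDu(h)-Du(0)-S^TDu(0)-Yh,\\
D^2w&=U(1)^TD^2u(h)U(1)-Y-\partial_hD^2u(0)-S^TY-YS+O(\rho^2).
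\end{align*}
The first line gives \eqref{Dw}. For a function $\gamma$ of $t$ write $\cR[\gamma]=\gamma(1)-\gamma(0)-\gamma'(0)$. Since $|\tr(\sF(S-Z)^TY)|\le C\rho^2\sqrt{\cE\cF}$, the second line gives
\begin{equation}\label{w1}
F^{ij}w_{ij}=\tr\big(\sF\,\cR[U(t)^TD^2u(th)U(t)]\big)+O\big(\rho^2(\cE+\cF)\big).
\end{equation}

Let $\tilde\Psi(t)$ and $\tilde B(t)$ be the values of $\Psi$ and $B$ at $(th,u(th),Du(th))$. By \eqref{inv} and \eqref{local}, $F(U(t)^TG(th)U(t))=\tilde\Psi(t)$. The concavity of $F$ therefore shows that
\[
\gamma(t)=\tr\big(\sF\,U(t)^TG(th)U(t)\big)-\tilde\Psi(t)
\]
attains its minimum over $[-1,1]$ at $t=0$. Hence $\gamma'(0)=0$ and $\cR[\gamma]\ge0$. Together with \eqref{w1}, this yields
\begin{equation}\label{w2}
F^{ij}w_{ij}\ge\cR[\tilde\Psi]-\tr\big(\sF\,\cR[U^T\tilde BU]\big)-C\rho^2(\cE+\cF).
\end{equation}

Now expand $\Psi$ and $B$ about $(0,u(0),Du(0))$. As $B$ is affine in $p$, Taylor's formula gives
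\begin{align*}
\cR[\tilde\Psi]&=\Psi_u\,w(0)+\Psi_p\cdot(q-Yh)+O(|q|^2+|h|^2),\\
\cR[\tilde B]&=B_u\,w(0)+\sum_i(q-Yh)_iB^i+O(|q||h|+|h|^2).
\end{align*}
With $\hat B=\tilde B(1)-\tilde B(0)=O(|q|+|h|)$, we also have
\begin{gather*}
\cR[U^T\tilde BU]=\cR[\tilde B]+Z^T\hat B+\hat BZ+O(\rho^2),\\
|\tr(\sF Z^T\hat B)|\le C|q|\sqrt{\cF}\,|E|_F+C\cF(|q||h|+\rho^2).
\end{gather*}
So the right hand side of \eqref{w2} equals $-\beta\cdot(q-Yh)$, up to the error terms listed in \eqref{Lw}. By \eqref{Dw},
\[
\beta\cdot Dw=\beta\cdot(q-Yh)+q\cdot S\beta+O(\cF|h|^2).
\]
Adding this to \eqref{w2} proves \eqref{Lw}.
\end{proof}

For a parameter $\Lambda\ge1$ define
\[
\phi=e^{\Lambda(K-u)},\qquad \Pi(x,h)=\tfrac12e^{-\phi(x)}|h|^2,
\]
and note that $1\le\phi\le C_\Lambda$. We shall use $\Pi$ as a penalty. The rotation $E$ is chosen so that the terms quadratic in $D\phi$ which come from differentiating $\Pi$ cancel to leading order.

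\begin{lemma}\label{key}
There are uniform positive constants $c_1,C_1,\Lambda_0$, and for each $\Lambda\ge\Lambda_0$ a constant $\mu_\Lambda\ge1$, with the following property. Let $\mu\ge\mu_\Lambda$, let $h$ maximize $W(x_0,\cdot)-\mu\Pi(x_0,\cdot)$ over $T_{x_0}M$, and put
\[
\nu=\mu e^{-\phi(x_0)},\qquad q=\nu h.
\]
Then $|q|\le4K$, and there is a smooth vector field $V$ near $x_0$, with $V(x_0)=h$, such that the functions
\[
\pi(x)=\Pi(x,V(x)),\qquad z(x)=W(x,V(x))-\mu\pi(x)
\]
satisfy at $x_0$
\begin{gather}
|Dz-q+Yh|\le C_\Lambda|h|,\label{Dz}\\
\mu|D\pi|_F\le C\nu|h|^2\sqrt{\cF}+C_\Lambda|h|\big(|Dz|_F+|h|\sqrt{\cE+\cF}\big),\label{Dpi}
\end{gather}
and
\begin{equation}\label{Lz}
\begin{aligned}
Lz\ge{}&\big(c_1\Lambda\nu|h|^2-C_1W(x_0,h)\big)\cF-C|q|^2\\
&-|Dz|_F^2-C_\Lambda|h|^2(\cE+\cF).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Comparison with the zero vector gives $\frac\nu2|h|^2\le W(x_0,h)\le2K|h|$. Thus $W(x_0,h)\ge0$ and $|q|\le4K$. By taking $\mu_\Lambda$ large we can therefore make $\nu^{-1}$ and $|h|$ as small as we wish in terms of $\Lambda$. In particular $|h|<r_0$, and the first order condition at $h$ reads $Du(h)-Du(0)=\nu h$. So $q$ has the same meaning as in Lemma \ref{twopoint}.

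Let $\zeta=D\phi(0)$, so that $|\zeta|\le C_\Lambda$, and set
\[
E_1=\tfrac12\big(h\zeta^T+(J_0h)(J_0\zeta)^T\big),\qquad E=E_1-E_1^T.
\]
The matrix $E_1$ commutes with $J_0$, so $E\in\mathfrak u(n)$. Since $\sF$ commutes with $J_0$, and $\xi\perp J_0\xi$ for every $\xi$,
\begin{equation}\label{E1}
E_1^Th=\tfrac12|h|^2\zeta,\qquad
|E_1|_F^2\le\tfrac12|h|^2|\zeta|_F^2,\qquad
|E_1^T|_F^2\le\tfrac12|\zeta|^2|h|_F^2.
\end{equation}
We have $\rho=|h|+|E|\le C_\Lambda|h|$, so we may assume $|E|\le1$ and $\rho^2\le|h|$. Take $S$ and $V$ from Lemma \ref{twopoint}, and write
\[
S=E_1+S_1,\qquad \tau=|h|\sqrt{\cF}+|\zeta||h|_F .
\]
Then $S_1=-E_1^T+O(|h|)$, and hence
\begin{equation}\label{S1}
|S_1|_F\le C\tau,\qquad |E|_F\le|h||\zeta|_F+\tau .
\end{equation}

The metric is $\delta_{ij}+O(|x|^2)$. So at the origin, by \eqref{E1},
\begin{equation}\label{pi1}
\mu D\pi=\nu\big(S^Th-\tfrac12|h|^2\zeta\big)=S_1^Tq .
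\end{equation}
With \eqref{Dw} this gives $Dz=q-Yh+E_1^Tq+O(|h|^2)$, and \eqref{Dz} follows. In turn \eqref{Dz} implies
\begin{equation}\label{qF}
|q|_F\le|Dz|_F+C_\Lambda|h|\sqrt{\cE+\cF}.
\end{equation}
By \eqref{S1} and \eqref{pi1}, $\mu|D\pi|_F\le C|q|\tau\le C\nu|h|^2\sqrt{\cF}+C_\Lambda|h||q|_F$. Now \eqref{qF} gives \eqref{Dpi}.

Differentiating $\pi$ twice, we obtain
\begin{align*}
\mu L\pi={}&q\cdot S\beta-\tfrac\nu2|h|^2L\phi+O(\nu|h|^2\cF)\\
&+\nu\big(|S|_F^2-2\zeta^T\sF S^Th+\tfrac12|h|^2|\zeta|_F^2\big).
\end{align*}
By \eqref{E1}, the last bracket is nonpositive when $S$ is replaced by $E_1$. Hence it is at most $4|h||\zeta|_F|S_1|_F+|S_1|_F^2$. We subtract $\mu L\pi$ from \eqref{Lw}. The terms $q\cdot S\beta$ cancel. Using \eqref{S1} and $|q|\sqrt{\cF}\le\nu\tau$, we get
\begin{equation}\label{z1}
\begin{aligned}
Lz\ge{}&\tfrac\nu2|h|^2L\phi-C\nu\big(|h||\zeta|_F\,\tau+\tau^2\big)\\
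&-C|q|^2-C_1W(x_0,h)\cF-C_\Lambda|h|^2(\cE+\cF).
\end{aligned}
\end{equation}
By \eqref{Lu},
\[
L\phi=-\Lambda\phi Lu+\phi^{-1}|\zeta|_F^2\ge c\Lambda\phi\cF+\phi^{-1}|\zeta|_F^2-C_\Lambda .
\]
Young's inequality and $\phi\ge1$ give
\[
C\nu\big(|h||\zeta|_F\,\tau+\tau^2\big)\le\frac{\nu|h|^2|\zeta|_F^2}{2\phi}+C\phi\nu|h|^2\cF+\frac{C_\Lambda}{\nu}|q|_F^2 .
\]
So the first line on the right of \eqref{z1} is at least
\[
\big(\tfrac c2\Lambda-C\big)\phi\nu|h|^2\cF-\frac{C_\Lambda}{\nu}\big(|q|^2+|q|_F^2\big).
\]
Take $c_1=c/4$, and choose $\Lambda_0$ so that $\frac c2\Lambda-C\ge c_1\Lambda$ for $\Lambda\ge\Lambda_0$. Then take $\mu_\Lambda$ so large that $C_\Lambda/\nu\le1/2$ in the last display. Using \eqref{qF}, we arrive at \eqref{Lz}.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

As shown in Section 2, it suffices to prove Theorem \ref{thm2}. We first deduce it from the following statement, which is proved afterwards.

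\medskip
\noindent\textbf{Claim.} \emph{For every $N\ge2$ there is a smooth $1$-form $\eta$ on $M$ with $|du-\eta|\le1/N$ and $\|\eta\|_{C^2}\le C_N$.}
\medskip

Let $N\ge2$ and $\Lambda\ge\Lambda_0$ be constants to be chosen, and put $\varphi=N|du-\eta|^2$. Then $0\le\varphi\le\frac12$. At the center of normal coordinates we have $D\varphi=2N(Y-D\eta)^T(Du-\eta)$. Together with \eqref{Lgrad}, this gives
\begin{equation}\label{varphi}
|D\varphi|\le2\ell+C_N,\qquad |D\varphi|_F\le2\sqrt{\cE}+C_N\sqrt{\cF},\qquad L\varphi\ge N\cE-C_N\cF .
\end{equation}
Define
\[
\mu_*=\sup_{x\in M,\ h\ne0}\frac{W(x,h)}{(1-\varphi(x))\Pi(x,h)},
\]
which is finite by \eqref{Wbound}. It is enough to bound $\mu_*$ from above. Indeed, we then have $W(x,h)\le C|h|^2$, and letting $h\to0$ bounds the eigenvalues of $\nabla^2u$ from above. The lower bound follows from $\Delta u\ge-C$.

We may thus assume $\mu_*\ge4\mu_\Lambda$. Consider on $TM$ the test function
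\[
W(x,h)-\frac{\mu_*}2(1-\varphi(x))\Pi(x,h).
\]
It is positive somewhere, and it is negative for large $|h|$. So it attains a positive maximum at some $(x_0,h)$ with $h\ne0$. Put
\[
\mu=\frac{\mu_*}2(1-\varphi(x_0))\ge\mu_\Lambda,\qquad \theta=\frac{\mu_*}{2\mu}\in[1,2],
\]
and take $\nu,q,V,\pi,z$ from Lemma \ref{key}. The definition of $\mu_*$ gives
\begin{equation}\label{Wup}
W(x_0,h)\le\nu|h|^2.
\end{equation}
Along $V$ the test function equals $z+\theta\mu(\varphi-\varphi(x_0))\pi$, and it has a local maximum at $x_0$. Since $\mu\pi(x_0)=\nu|h|^2/2$, at this point we have
\begin{gather}
Dz=-\tfrac\theta2\nu|h|^2D\varphi,\label{crit}\\
0\ge Lz+\tfrac\theta2\nu|h|^2L\varphi-4\mu|D\varphi|_F|D\pi|_F.\label{second}
\end{gather}
Recall that $\nu|h|=|q|\le4K$. By \eqref{varphi} and \eqref{crit},
\begin{equation}\label{Dz2}
|Dz|\le(C\ell+C_N)|h|,\qquad |Dz|_F\le C_N|h|\sqrt{\cE+\cF}.
\end{equation}
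Insert the first of these bounds in \eqref{Dz}, divide by $|h|$, and use \eqref{ell}. This gives
\begin{equation}\label{nu}
\nu\le C\cE+C_{N,\Lambda},
\end{equation}
where $C$ does not depend on $N$ or $\Lambda$. From \eqref{Lz}, \eqref{Wup} and \eqref{Dz2} we get
\[
\frac{Lz}{\nu|h|^2}\ge(c_1\Lambda-C_1)\cF-C\nu-\frac{C_{N,\Lambda}}\nu(\cE+\cF).
\]
From \eqref{Dpi}, \eqref{varphi} and \eqref{Dz2} we get
\[
\frac{4\mu|D\varphi|_F|D\pi|_F}{\nu|h|^2}\le\cE+C_N\cF+\frac{C_{N,\Lambda}}\nu(\cE+\cF).
\]
Substituting these inequalities, \eqref{varphi} and \eqref{nu} into \eqref{second}, we find
\[
0\ge\Big(\frac N2-C\Big)\cE+(c_1\Lambda-C_N)\cF-\frac{C_{N,\Lambda}}\nu(\cE+\cF)-C_{N,\Lambda}.
\]
Choose first $N$ and then $\Lambda$ so that the first two coefficients are at least $2$. Then either $\nu\le C_{N,\Lambda}$ or $\cE+\cF\le C_{N,\Lambda}$. By \eqref{nu}, $\nu$ is bounded in both cases, and so is $\mu_*\le4e^{\phi(x_0)}\nu$. This proves Theorem \ref{thm2}, given the Claim.

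\medskip
The Claim follows from the next two lemmas, which do not use the argument above. We choose the parameter $\Lambda$ anew, as
\[
\Lambda=\max\{1,\ \Lambda_0,\ (3C_1+1)/c_1\}.
\]
This is a uniform constant, so we no longer record dependence on it. Fix a uniform $\delta>0$ with $4\delta K^2e^{\phi}\le1$ on $M$, and put
\[
\mu_0=\max\{\mu_\Lambda,\ 2/\delta,\ 4/r_0\},\qquad \mu_j=2^j\mu_0 .
\]
For $j\ge0$ define the continuous function
\[
s_j(x)=\max_{h\in T_xM}\big(W(x,h)-\mu_j\Pi(x,h)\big).
\]
The first inequality in \eqref{Wbound} gives
\begin{equation}\label{sj}
0\le\mu_js_j\le2K^2e^\phi\le\frac1{2\delta}.
\end{equation}
The equation improves this bound on each term to a bound on the sum.

\begin{lemma}\label{sum}
For every $x\in M$ we have $\sum_{j=0}^\infty\mu_js_j(x)\le C$.
\end{lemma}

\begin{proof}
By the second inequality in \eqref{Wbound}, there is an integer $m$, depending on $u$, such that $s_j\equiv0$ for $j>m$. All sums below run over $0\le j\le m$, and no constant depends on $m$. Consider the test function
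\[
\Theta=\sum_j\big(\mu_js_j+\delta\mu_j^2s_j^2\big)+N_1|\nabla u|^2,
\]
where $N_1>0$ is to be chosen, and let $x_0$ be a maximum point. For each $j$ choose $h_j$ realizing $s_j(x_0)$, and take $\nu_j,q_j,z_j$ from Lemma \ref{key}. Note that $|q_j|\le C$ and $|h_j|\le C/\mu_j$. Put
\[
\Sigma=\sum_j\mu_j\nu_j|h_j|^2.
\]
Using $h_j$ as a competitor for $s_{j+1}(x_0)$, we get $s_{j+1}\ge s_j-\frac12\nu_j|h_j|^2$ at $x_0$. Equivalently,
\[
\mu_js_j\le\tfrac12\mu_{j+1}s_{j+1}+\tfrac12\mu_j\nu_j|h_j|^2 .
\]
We sum over $j$ and use $s_{m+1}=0$. Since $W(x_0,h_j)=s_j(x_0)+\frac12\nu_j|h_j|^2$, we obtain
\begin{equation}\label{Sigma}
\sum_j\mu_js_j(x_0)\le\Sigma,\qquad \sum_j\mu_jW(x_0,h_j)\le\tfrac32\Sigma .
\end{equation}
By \eqref{sj} and \eqref{Sigma}, $\max\Theta\le\frac32\Sigma+N_1K^2$. So it suffices to bound $\Sigma$ for a uniform choice of $N_1$.

Near $x_0$ we have $z_j\le s_j$, with equality at $x_0$. Also, $t+\delta t^2$ is increasing for $t>-1/(2\delta)$. Hence the smooth function obtained from $\Theta$ by replacing each $s_j$ with $z_j$ has a local maximum at $x_0$. With $\theta_j=1+2\delta\mu_js_j(x_0)\in[1,2]$, this gives
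\[
0\ge\sum_j\big(\theta_j\mu_jLz_j+2\delta\mu_j^2|Dz_j|_F^2\big)+N_1L|\nabla u|^2.
\]
We insert \eqref{Lz}, and \eqref{Lgrad} with $\eta=0$. By \eqref{Sigma} and the choice of $\Lambda$,
\[
\sum_j\theta_j\mu_j\big(c_1\Lambda\nu_j|h_j|^2-C_1W(x_0,h_j)\big)\ge(c_1\Lambda-3C_1)\Sigma\ge\Sigma .
\]
Moreover $\theta_j\mu_j\le\delta\mu_j^2$ and $\sum_j\mu_j|h_j|^2\le C$. Therefore
\begin{equation}\label{main}
0\ge\Sigma\cF+\sum_jI_j-C(\cE+\cF)+N_1(\cE-C\cF),
\end{equation}
where
\[
I_j=\delta\mu_j^2|Dz_j|_F^2-C\mu_j|q_j|^2 .
\]

We estimate $I_j$ in two ways. First, $I_j\ge-C\mu_j$ for every $j$. Second, \eqref{Dz} and \eqref{ell} give
\[
|q_j|^2\le2|Dz_j|^2+C\ell^2|h_j|^2\le C\ell\,|Dz_j|_F^2+C\ell^2\mu_j^{-2}.
\]
So there is a uniform constant $C_2$ such that $I_j\ge-C\ell^2/\mu_j$ whenever $\mu_j\ge C_2\ell$. Summing two geometric series and using \eqref{ell} again, we obtain
\[
\sum_jI_j\ge-C\sum_{\mu_j<C_2\ell}\mu_j-C\ell^2\sum_{\mu_j\ge C_2\ell}\frac1{\mu_j}\ge-C\ell\ge-C(\cE+\cF).
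\]
Thus \eqref{main} becomes
\[
0\ge\big(\Sigma-C(N_1+1)\big)\cF+(N_1-C)\cE ,
\]
with $C$ independent of $N_1$. Taking $N_1=C$ bounds $\Sigma$.
\end{proof}

\begin{lemma}\label{modulus}
Let $m\ge1$ be an integer, and let $x_0,x_1\in M$ be at distance $d\le2^{-m}/(m\mu_0)$. Then, in normal coordinates centered at $x_0$,
\[
|Du(x_1)-Du(x_0)|\le\frac C{\sqrt m}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{sum} there is an index $0\le j<m$ with
\[
\mu_j\big(s_j(x_0)+s_j(x_1)\big)\le C/m.
\]
Put $r=1/(\mu_j\sqrt m)$. Then $r\le r_0/4$, and both $d$ and $r^2$ are at most $r/\sqrt m$. For $i=0,1$ and $v\in T_{x_i}M$ with $|v|\le2r$,
\[
W(x_i,v)\le s_j(x_i)+2\mu_jr^2\le Cr/\sqrt m .
\]
Every point $y$ with $|y|=r$ has the form $\exp_{x_i}v$ with $|v|\le2r$, and in coordinates $v=y+O(d+r^2)$. Also $|u(x_i)-u(0)|\le Kd$. Writing $p_i=Du(x_i)$, we conclude that
\begin{equation}\label{upper}
u(y)-u(0)\le\min\{p_0\cdot y,\ p_1\cdot y\}+Cr/\sqrt m\qquad\text{for }|y|=r.
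\end{equation}
The minimum equals $\frac12(p_0+p_1)\cdot y-\frac12|(p_0-p_1)\cdot y|$. Its Euclidean average over the sphere is $-c\,r|p_0-p_1|$, where $c>0$ depends only on $n$.

Let $\bar u(t)$ be the Euclidean average of $u$ over $\{|y|=t\}$. This set is a geodesic sphere with unit normal $y/|y|$, and its area element is $1+O(t^2)$ times the Euclidean one. The divergence theorem, $\Delta u\ge-C$ and $|\nabla u|\le K$ therefore give $\bar u'(t)\ge-Ct$. Hence $\bar u(r)-u(0)\ge-Cr^2$. Averaging \eqref{upper}, we obtain
\[
c\,r|p_0-p_1|\le Cr^2+Cr/\sqrt m\le Cr/\sqrt m .\qedhere
\]
\end{proof}

\begin{proof}[Proof of the Claim]
Fix a finite atlas of relatively compact coordinate balls and a subordinate partition of unity. By Lemma \ref{modulus} and the gradient bound, the components of $du$ in these charts are bounded and have modulus of continuity $C|\log d|^{-1/2}$ at small distances $d$. Mollify them at a small scale $r$ and patch the results with the partition of unity. This gives a $1$-form $\eta$ with $|du-\eta|\le C|\log r|^{-1/2}$ and $\|\eta\|_{C^2}\le Cr^{-2}$. Choosing $r$ small in terms of $N$ proves the Claim, and completes the proof of Theorems \ref{thm1} and \ref{thm2}.
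\end{proof}

\begin{remark}\label{real}
The integrability of $J$ was not used. On an almost Hermitian manifold the equation still has the form \eqref{local}, and the proof is unchanged.

On a closed Riemannian manifold of dimension $n$, let $g=\chi(x,u)+A(x,u)[du]+\nabla^2u$, where $\chi$ and $A[du]$ are symmetric $2$-tensors. Let $\lambda(X)$ denote the usual eigenvalues, replace $U(n)$ by $O(n)$, let $P$ be an orthonormal frame, and take $E_1=\frac12h\zeta^T$ in Lemma \ref{key}. Then \eqref{E1} still holds, and the rest of the proof is the same. Thus Theorems \ref{thm1} and \ref{thm2} hold in this setting too, with no restriction on $k$.
\end{remark}

\begin{remark}\label{sharp}
The decay rate in \eqref{structure} is optimal; compare the counterexamples for curvature quotients in \cite{GRW}. For $\delta>0$, the function $f=-\sum_i\lambda_i^{-\delta}$ is concave on $\Gamma_n$, and $f_i\ge\delta(1+|\lambda|)^{-1-\delta}$. For $0<\epsilon\le1/4$ let $v_\epsilon$ solve
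\[
1+\tfrac12v''=\big(\epsilon+(v')^2\big)^{-1/\delta},\qquad v(0)=v'(0)=0.
\]
This is an autonomous first order equation for $v'$, with equilibria $\pm\sqrt{1-\epsilon}$. So $v_\epsilon$ is defined and convex on $\mathbb R$, with $|v_\epsilon'|<1$. Since $v_\epsilon''\ge2(2^{1/\delta}-1)$ wherever $|v'_\epsilon|\le1/2$, the function $|v_\epsilon'|$ has a positive lower bound on $\{|x|\ge1\}$ independent of $\epsilon$. Hence each derivative of $v_\epsilon'$ is bounded there uniformly in $\epsilon$.

Take a cutoff function $0\le\vartheta\le1$ equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. For a large $R$ independent of $\epsilon$, the function $u_\epsilon(x)=\vartheta(x/R)v_\epsilon(x)$ satisfies $u_\epsilon''\ge-1$. Regard it as a function of the first coordinate on the flat torus $\mathbb R^{2n}/(4R\mathbb Z)^{2n}$, and let $\chi=\omega$, $A=0$. Then $\lambda(g)=(1+\frac12u_\epsilon'',1,\dots,1)$, and $u_\epsilon$ solves \eqref{general} with
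\[
\Psi_\epsilon(x,p)=1-n-p_1^2-e_\epsilon(x_1),\qquad e_\epsilon=\big(1+\tfrac12u_\epsilon''\big)^{-\delta}-(u_\epsilon')^2 .
\]
Since $e_\epsilon=\epsilon$ on $[-R,R]$, the functions $e_\epsilon$ are bounded in every $C^m$ norm uniformly in $\epsilon$. The norms $\|u_\epsilon\|_{C^1}$ are also uniformly bounded, but $u_\epsilon''(0)\to\infty$ as $\epsilon\to0$.
\end{remark}

\end{document}
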